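\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\dl}{\delta}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Lg}{Lg}

\begin{document}
\allowdisplaybreaks
\title[The exact constant in Kolmogorov's theorem]
{The exact constant in Kolmogorov's\\ uniform limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The largest possible uniform distance $\psi(n)$ from the $n$-fold
convolution of a distribution on the line to the class of infinitely
divisible distributions is studied. The problem of finding its
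asymptotic behaviour goes back to Kolmogorov, and Arak proved that
$\psi(n)$ lies between two constant multiples of $n^{-2/3}$. It is
shown here that $n^{2/3}\psi(n)$ converges to
$(M/(96\pi e))^{1/3}=0.0678\ldots$, where
$M=\min_c\max_x|x^3-cx|\ph(x)$ and $\ph$ is the standard normal density.
Bernoulli distributions with success probability about
$0.561\,n^{-2/3}$ are asymptotically extremal. The lower bound comes from
testing the negative part of the quasi-L\'evy measure of a binomial
distribution. For the upper bound an arbitrary distribution is reduced
to one with boundedly many significant atoms, and the negative part of
the logarithm of the resulting multinomial distribution is compensated
by lattice translations.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a distribution on $\R$ and let $F^n$ be its $n$-fold
convolution. For a finite signed measure $\mu$ on $\R$ write
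$\|\mu\|_K=\sup_x|\mu((-\infty,x])|$. With $ID$ denoting the class of
infinitely divisible distributions on $\R$, define
\begin{equation}\label{1-1}
d(\sigma)=\inf_{D\in ID}\|\sigma-D\|_K,\qquad \psi(n)=\sup_F d(F^n),
\end{equation}
where the supremum is over all distributions, with no moment or
regularity condition. Kolmogorov's first uniform limit theorem
\cite{K56} states that $\psi(n)\to0$, and the determination of the
asymptotic behaviour of $\psi(n)$ is known as Kolmogorov's problem. His
bound $O(n^{-1/5})$ was improved to $O(n^{-1/3}\log^2n)$ by Prokhorov
\cite{Pro} and to $O(n^{-1/3})$ by Kolmogorov \cite{K63}; see also Le Cam
\cite{LC}. Meshalkin \cite{M60,M61} obtained the upper bound
$O(n^{-2/3})$ for binomial distributions, treated multinomial
distributions, and bounded $\psi(n)$ from below by $n^{-2/3}$ up to a
logarithmic factor. Arak \cite{A81,A82} then found the order:
\begin{equation}\label{1-2}
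C_1n^{-2/3}\le\psi(n)\le C_2n^{-2/3}
\end{equation}
with positive absolute constants $C_1,C_2$. Presman \cite{Pre} gave
approximations of optimal order for binomial distributions with arbitrary
parameters. Further results are found in Arak and Zaitsev \cite{AZ},
Chistyakov \cite{Ch}, and \v{C}ekanavi\v{c}ius and Novak \cite{CN}. For
normal approximation, the asymptotically exact constant has been known
since Esseen \cite{Es}. For \eqref{1-2}, as far as we know, it has
remained open whether $n^{2/3}\psi(n)$ converges and which distributions
are the hardest to approximate.

In this paper we find the limit and an extremal sequence. Let $\ph$ be
the standard normal density and put
\begin{equation}\label{1-3}
M=\min_{c\in\R}\,\max_{x\in\R}|x^3-cx|\,\ph(x),\qquad
A=\frac{\ph(1)}2,\qquad B=\frac M{12}.
\end{equation}
Our main result, Theorem \ref{t6a}, is that
\begin{equation}\label{1-4}
\lim_{n\to\infty}n^{2/3}\psi(n)=(A^2B)^{1/3}
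=\Bigl(\frac{M}{96\pi e}\Bigr)^{1/3}=0.0678\ldots .
\end{equation}
It will also be shown that, if $\beta_n$ is the binomial distribution
with parameters $n$ and $p\sim\ka n^{-2/3}$, then
\begin{equation}\label{1-5}
\lim_{n\to\infty}n^{2/3}d(\beta_n)=\min(A\ka,\,B\ka^{-2}).
\end{equation}
The right-hand side is largest for $\ka=(B/A)^{1/3}\approx0.561$, where
it equals the constant in \eqref{1-4}. Thus, to first order, no
distribution is harder to approximate than a suitable two-point
distribution. The proofs do not use \eqref{1-2}.

The two terms in \eqref{1-5} have the following meaning. For $p<1/2$ the
logarithmic series gives
\begin{equation}\label{1-6}
\begin{split}
\wh\beta_n(t)&=\exp\int(e^{itx}-1)\,\nu_\beta(dx),\\
\nu_\beta&=n\sum_{j=1}^\infty\frac{(-1)^{j+1}}{j}
\Bigl(\frac p{1-p}\Bigr)^j\dl_j .
\end{split}
\end{equation}
In the terminology of Lindner and Sato \cite{LS}, $\beta_n$ is
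quasi-infinitely divisible with quasi-L\'evy measure $\nu_\beta$. The
main obstacle to infinite divisibility is the negative mass at the point
$2$. One may discard it and use a Poisson distribution. The error is then
asymptotic to $Ap$, as is known from Deheuvels and Pfeifer \cite{DP}. Or
one may translate by one lattice step, which makes room for positive
L\'evy mass at $-1$ and $2$. This device, used by Presman \cite{Pre},
repairs the variance at the price of an error in the fourth cumulant, and
its best version leads to $B\ka^{-2}$. We show that no infinitely
divisible distribution does asymptotically better than the better of the
two. The larger part of the paper shows that, for an arbitrary $F$, every
other obstacle can be removed at a cost of $o(n^{-2/3})$.

Section 2 constructs the test functions attached to $A$ and $B$, and
Section 3 uses them to prove the lower bound in \eqref{1-5}. In Section 4
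an arbitrary $F$ is replaced by a distribution which is almost carried by
a bounded number of points. Section 5 treats the multinomial
distributions arising in this way. In Section 6 we return to the line and
prove \eqref{1-4} and \eqref{1-5}.

Throughout, $\ep=n^{-2/3}$ and $L=\log n$, and dependence on $n$ is
usually suppressed. Products and powers of measures are convolutions,
$\dl_x$ is the unit mass at $x$, and $\dl_0$ is also written as $1$. The
Fourier transform of $\mu$ is $\wh\mu$, its reflection is $\check\mu$, and
its total variation norm is $\|\mu\|$. We put
$\|\mu\|_I=\sup_{a<b}|\mu((a,b])|$. Then
\[
\|\mu\|_K\le\|\mu\|_I\le2\|\mu\|_K,\qquad
\|\mu\mu'\|_K\le\|\mu\|_K\|\mu'\|.
\]
In estimates, $c$ and $C$ are positive constants which do not depend on
$n$ and may change from line to line.

\section{A Chebyshev problem and its test functions}

The constants $A$ and $B$ have the following dual description.

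\begin{lem}\label{l2a}
The minimum in \eqref{1-3} is attained at some $c_0>0$. For $k=2$ and
$k=4$ there is a step function
$T_k=\sum_j\alpha_j1_{(-t_j,t_j]}$ with $\sum_j|\alpha_j|=1/2$ such that
\[
g_k(y)=\int T_k(x)\ph(x-y)\,dx
\]
is even, is strictly increasing on $[0,\infty)$, and satisfies
\[
g_k^{(j)}(0)=0\quad(1\le j<k),\qquad g_2''(0)=2A,\qquad g_4^{(4)}(0)=12B.
\]
\end{lem}

\begin{proof}
For any step function of the stated form, $g_k$ is even and
$g_k^{(l)}(0)=2\sum_j\alpha_j\ph^{(l-1)}(t_j)$ for even $l\ge2$. For
$k=2$ take $T_2=-\frac121_{(-1,1]}$.

Let $w_c(x)=(cx-x^3)\ph(x)$. The continuous functions
$m_1(c)=\sup_{x\ge0}w_c(x)$ and $m_2(c)=\sup_{x\ge0}(-w_c(x))$ are
nondecreasing and nonincreasing, respectively. Also $m_1(0)=0<m_2(0)$, and
$m_1(c)\to\infty$ as $c\to\infty$. Hence they agree at some $c_0>0$, and
their common value there is $M$. Choose $0<t_1<\sqrt{c_0}<t_2$ with
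$w_{c_0}(t_1)=M$ and $w_{c_0}(t_2)=-M$. Define $T_4$ by taking
$\alpha_1>0>\alpha_2$ with
\[
|\alpha_1|+|\alpha_2|=1/2,\qquad
\alpha_1t_1\ph(t_1)+\alpha_2t_2\ph(t_2)=0.
\]
Then $g_4''(0)=0$. Since
\begin{equation}\label{2-1}
\ph'''+(3-c_0)\ph'=w_{c_0},
\end{equation}
we get $g_4^{(4)}(0)=2\sum_j\alpha_jw_{c_0}(t_j)=M=12B$. Finally,
$g_4'(y)/\ph(y)$ is a nonzero linear combination of $e^{\pm t_1y}$ and
$e^{\pm t_2y}$. By Rolle's theorem it has at most three real zeros,
counted with multiplicity. It has a triple zero at the origin, so
$g_4'>0$ on $(0,\infty)$.
\end{proof}

\noindent{\it Remark.} The numbers $t_1^2$ and $t_2^2$ are the roots of
$y^2-(3+c_0)y+c_0=0$. Solving $m_1(c)=m_2(c)$ numerically gives
$c_0\approx1.6404$ and $M\approx0.25634$. These values play no part in
the proofs.

\section{Lower bounds for binomial distributions}

In this section $p/\ep\to\ka\in(0,\infty)$ and
$\beta=(1-p+p\dl_1)^n$. Put $\la=np$ and $h=\la^{-1/2}$, so that $h$ is of
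order $n^{-1/6}$ and $h^4\sim\ka^{-2}\ep$. By \eqref{1-6},
\begin{equation}\label{3-1}
\nu_\beta(\{2\})\sim-np^2/2,\qquad
\sum_{j\ge3}j^4|\nu_\beta(\{j\})|=O(np^3),\qquad np^2\to0 .
\end{equation}
We first describe the infinitely divisible distributions close to $\beta$.

\begin{lem}\label{l3a}
Suppose that $D=D_n\in ID$ and $\|D-\beta\|_K=O(\ep)$ along a sequence of
values of $n$. Then, for large $n$,
\[
\wh D(t)=\exp\Bigl[ibt+\int(e^{itx}-1)\,\nu(dx)\Bigr],
\]
where $b\in\Z$, $\nu$ is a finite measure, and
$\nu(\R\setminus\Z)=O(n^{-1/2}L)$. Moreover, with $N=\nu-\nu_\beta$, the
function
\[
\Delta(s)=ibhs+\int(e^{ishx}-1)\,N(dx)
\]
satisfies
\begin{equation}\label{3-2}
|\Delta(s)|\le C\ep L\,(1+s^4),\qquad s\in\R.
\end{equation}
\end{lem}

\begin{proof}
Let $J=[\la-L/h,\la+L/h]$. Bernstein's inequality gives
$\beta(J^c)=O(n^{-1})$, and hence $D(J^c)=O(\ep)$. The masses of $D$ and
$\beta$ at any point differ by $O(\ep)$. Summing over $J\cap\Z$, we get
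$D(\Z)\ge1-\theta$ with $\theta=O(n^{-1/2}L)$. An infinitely divisible
distribution with an atom has no Gaussian part and has finite L\'evy
measure (\cite{Sa}, Theorem 27.4). So $\wh D$ has the stated form with
some real $b$. For integers $j$ we have $|\wh D(2\pi j)|\ge1-2\theta$,
whence $\int(1-\cos2\pi jx)\,\nu(dx)\le3\theta$. Averaging over
$1\le j\le l$ and letting $l\to\infty$ gives
$\nu(\R\setminus\Z)\le3\theta$. Therefore
$D(b+\Z)\ge e^{-3\theta}>\theta$, which forces $b\in\Z$.

Integration by parts over $J$ shows that
$\wh D(hs)-\wh\beta(hs)=O(\ep L)$ for $|s|\le2$. There $|\wh\beta(hs)|\ge c$.
Since $\wh D(hs)=\wh\beta(hs)e^{\Delta(s)}$ and $\Delta$ is continuous
with $\Delta(0)=0$, it follows that
\begin{equation}\label{3-3}
\Delta(s)=O(\ep L),\qquad |s|\le2 .
\end{equation}
For $0<s\le1$ write
\[
W_s(x)=(1-\cos shx)(1-\cos sh(x-1))=\sum_{|j|\le2}a_je^{ijshx}.
\]
The $a_j$ are bounded, and $\sum a_j=\sum ja_j=0$ because $W_s$ has a
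double zero at $0$. Thus $\int W_s\,dN=\sum a_j\Delta(js)=O(\ep L)$. As
$W_s(1)=0$, \eqref{3-1} now gives $\int W_s\,d\nu=O(\ep L)$.

For every real $a$ we have $1-\cos sa\ge c\min(1,a^2)$ outside a set of
$s\in[0,1]$ of measure at most $1/3$. Consequently
$\int_0^1W_s(x)\,ds\ge c\min(1,h^4x^4)$ for $x\notin(-1,2)$. Together with
\eqref{3-1} and the bound for $\nu(\R\setminus\Z)$, this yields
\begin{equation}\label{3-4}
\int_{\R\setminus\{1\}}\min(1,h^4x^4)\,|N|(dx)=O(\ep L).
\end{equation}
For $|x|\ge1$ we have $\min(1,h^2x^2)\le h^{-2}\min(1,h^4x^4)$. Taking the
real part of \eqref{3-3} at $s=1$, we therefore obtain
\[
(1-\cos h)\,|N(\{1\})|=O(\ep L+h^{-2}\ep L+h^2\theta).
\]
So \eqref{3-4} holds with the integral extended over all of $\R$. Expand
$e^{ishx}$ to third order on $\{|hx|\le1\}$. We see that $\Delta(s)$ is a
polynomial of degree at most three plus $O(\ep L(1+s^4))$. By \eqref{3-3}
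the coefficients of this polynomial are $O(\ep L)$, and \eqref{3-2}
follows.
\end{proof}

\begin{thm}\label{t3a}
For every sequence $D_n\in ID$,
\[
\liminf_{n\to\infty}\ep^{-1}\|D_n-\beta\|_I\ge2\min(A\ka,B\ka^{-2}).
\]
In particular, $\liminf\ep^{-1}d(\beta)\ge\min(A\ka,B\ka^{-2})$.
\end{thm}

\begin{proof}
We may pass to a subsequence along which the lower limit is a finite
limit, so that Lemma \ref{l3a} applies. We may further assume that either
$b\le0$ for all $n$, or $b\ge1$ for all $n$. Put $k=2$ in the first case
and $k=4$ in the second.

If $f(y)=\int e^{isy}m(s)\,ds$ with $\int(1+s^4)|m(s)|\,ds<\infty$, define
\[
\Lambda f=\int\Delta(s)m(s)\,ds=bhf'(0)+\int(f(hx)-f(0))\,N(dx).
\]
For fixed $f$ we have $\Lambda f=O(\ep L)$ by \eqref{3-2}.

Fix $\gamma>1$. Let $g$ and $g^\circ$ be the convolutions of
$T_k(\cdot/\gamma)$ with the centred normal distributions of variances
$\gamma^2$ and $\gamma^2-1$. Thus $g(y)=g_k(y/\gamma)$. The function
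$\tau(s)=(2\pi)^{-1}\int T_k(x/\gamma)e^{-isx}dx$ is bounded. From the
form of $T_k$,
\begin{align*}
\tfrac12\|D-\beta\|_I&\ge\int g^\circ(h(x-\la))\,(D-\beta)(dx)\\
&=\int\tau(s)e^{-(\gamma^2-1)s^2/2}e^{-ish\la}
\bigl(\wh D(hs)-\wh\beta(hs)\bigr)ds.
\end{align*}
For $|s|\le L$ we have $e^{-ish\la}\wh\beta(hs)=e^{-s^2/2}+O(hL^3)$ and
$e^{\Delta(s)}-1=\Delta(s)+O(\ep^2L^{10})$. The range $|s|>L$ contributes
$o(\ep)$ both to the last integral and to $\Lambda g$. Hence
\begin{equation}\label{3-5}
\tfrac12\|D-\beta\|_I\ge\Lambda g+o(\ep).
\end{equation}

Next we adapt $g$ to the lattice. Let
\[
\Pi_2(x)=x(x-1),\qquad \Pi_4(x)=(x+1)x(x-1)(x-2),
\]
and $f(y)=(g(y)-g(0))e^{y^2}$. Then $f$ has a zero of order $k$ at $0$, and
$a=f^{(k)}(0)/k!$ equals $A\gamma^{-2}$ if $k=2$ and $B\gamma^{-4}/2$ if
$k=4$. Let $Q$ be the polynomial of degree less than $k$ which agrees with
$f$ at the points $hx$ with $\Pi_k(x)=0$. By Newton's interpolation
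formula its coefficients are $O(h)$. So
$\widetilde g(y)=g(y)-Q(y)e^{-y^2}$ satisfies
$\Lambda\widetilde g=\Lambda g+O(h\ep L)$. Put
$R(x)=\widetilde g(hx)-\widetilde g(0)$. Then
\begin{equation}\label{3-6}
\Lambda g=bR'(0)+\int R\,d\nu-\int R\,d\nu_\beta+o(\ep).
\end{equation}
The interpolation remainder formula gives
\[
R(x)=e^{-h^2x^2}h^k\,\Pi_k(x)\,f^{(k)}(y_x)/k!,\qquad
|y_x|\le h\max(2,|x|).
\]
Choose $y_0>0$ with $f^{(k)}>0$ on $[-y_0,y_0]$. For large $n$, $R(x)$ has
the sign of $\Pi_k(x)$ when $|hx|\le y_0$. When $|hx|>y_0$, Lemma
\ref{l2a} gives $R(x)\ge g(y_0)-g(0)-O(h)>0$. Thus $R\ge0$ outside
$(-1,2)$. Also $R(0)=R(1)=0$, $|R(x)|\le Ch^k(1+|x|)^k$, and
\[
R'(0)=(a+o(1))h^k\Pi_k'(0).
\]
It follows that
\[
\int R\,d\nu\ge-Ch^k\nu(\R\setminus\Z)\ge-Cn^{-5/6}L .
\]

If $k=2$, then $b\le0$ and $\Pi_2'(0)=-1$, so $bR'(0)\ge0$. By \eqref{3-1},
\[
-\int R\,d\nu_\beta=(a+o(1))h^2np^2=(A\gamma^{-2}\ka+o(1))\,\ep.
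\]
If $k=4$, then $\int R\,d\nu_\beta=o(\ep)$ by \eqref{3-1}. Since $b\ge1$
and $\Pi_4'(0)=2$,
\[
bR'(0)\ge(2a+o(1))h^4=(B\gamma^{-4}\ka^{-2}+o(1))\,\ep .
\]
Insert these estimates in \eqref{3-6} and \eqref{3-5}, and let
$\gamma\downarrow1$.
\end{proof}

\section{Reduction to boundedly many atoms}

In this section all constants are absolute, and $n$ is assumed to exceed a
sufficiently large absolute constant.

\begin{thm}\label{t4a}
There is a constant $R$ with the following property. For every
distribution $F$ on $\R$ and every large $n$ there is a distribution
$\widetilde F$ such that $\|F^n-\widetilde F^n\|_K\le R/n$ and some set of
at most $R$ points has $\widetilde F$-measure at least $1-Rn^{-3/4}$.
\end{thm}

The principle that a concentrated sum has summands with arithmetic
structure is the basis of Arak's proof of \eqref{1-2}. It is also the basis
of inverse Littlewood--Offord theory; see Eliseeva et al.\ \cite{EGZ} for
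the connection. The form used below, a maximal family without small integer
relations, is taken from Tao and Vu \cite{TV}. We combine it with an entropy
argument of the kind used for random walks by Kaimanovich and Vershik
\cite{KV}, and with moment matching as in Tchakaloff's theorem \cite{Tc}.
The first lemma shows that the concentration may be assumed.

\begin{lem}\label{l4a}
For every $F$ there is a distribution $F_0$, carried by at most $n^2$
points, such that $\|F^n-F_0^n\|_K\le2/n$ and $F_0^n$ has an atom of mass
at least $1/(4n^2)$.
\end{lem}

\begin{proof}
Let $F'$ put mass $n^{-2}$ at a quantile of $F$ of each of the orders
$(j-\frac12)n^{-2}$, $1\le j\le n^2$. Then
$\|F^n-(F')^n\|_K\le n\|F-F'\|_K\le1/n$. Let $\tau$ be the length of a
shortest closed interval with $(F')^n$-measure at least $1/n$. If $\tau=0$,
take $F_0=F'$. Otherwise obtain $F_0$ from $F'$ by rounding down to
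multiples of $\tau/(2n)$. This lowers a sum of $n$ terms by at most
$\tau/2$, so $\|(F')^n-F_0^n\|_K\le1/n$ by the minimality of $\tau$. With
probability at least $1/n$ the rounded sum lies in a fixed interval of
length $3\tau/2$, which contains at most $3n+1$ lattice points.
\end{proof}

Put $m=\lfloor n^{1/13}\rfloor$.

\begin{lem}\label{l4b}
Let $V$ be a distribution carried by at most $n^2$ points, and suppose that
$V^{m^3}$ has an atom of mass at least $n^{-3}$. Then there are a set $K$
with $V(K)\ge1-m^{-1/3}$ and a measure $W\ge0$ of total mass $V(K)$,
carried by at most $R_0$ points, such that
\[
\|(V|_K-W)\,V^{m^3}\|\le n^{-2}.
\]
Here $R_0$ is an absolute constant.
\end{lem}

\begin{proof}
We begin by bounding the entropy $H(V^m)$. Let
$f_j(x)=(V\check V)^j(\{x\})$ and $l=m^3$. We have
$f_j(x)\le f_j(0)=\int|\wh V|^{2j}$, the integral being taken with respect
to the Haar probability on the dual of the discrete group generated by the
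atoms of $V$. By assumption $f_l(0)\ge n^{-6}$. Jensen's inequality gives
\[
\sum_xf_m(x)f_l(x)=f_{l+m}(0)\ge f_l(0)^{1+m/l}\ge f_l(0)(1-6m^{-2}L).
\]
Hence $\Gamma=\{x:f_l(x)\ge f_l(0)/2\}$ satisfies
\[
\#\Gamma\le2n^6,\qquad (V\check V)^m(\Gamma^c)\le12m^{-2}L .
\]
Since $(V\check V)^m$ has at most $n^{4m}$ atoms,
\[
H(V^m)\le H((V\check V)^m)\le\log2+\log(2n^6)+48m^{-1}L^2\le7L .
\]
As $V^{m-1}$ is a convolution factor of $(V\check V)^m$, there is also a
translate $\Gamma'$ of $\Gamma$ with $V^{m-1}(\Gamma')\ge3/4$.

Let $X_1,\ldots,X_m$ be independent with distribution $V$ and sum $S$. By
independence the mutual informations satisfy $\sum_jI(X_j;S)\le H(S)$, so
$I(X_1;S)\le7L/m$. Pinsker's inequality turns this into
\[
\sum_xV(\{x\})\,\|\dl_xV^{m-1}-V^m\|^2\le14L/m .
\]
Let $K$ be the set of atoms $x$ of $V$ with
$\|\dl_xV^{m-1}-V^m\|\le m^{-1/4}$. Then
$V(K^c)\le14Lm^{-1/2}\le m^{-1/3}$. Fix $a\in K$. The function
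\[
|y|_*=\|(\dl_y-1)V^{m-1}\|
\]
is even and subadditive, and $|y|_*\le2m^{-1/4}$ on $K-a$.

Put $\ell=\lfloor m^{1/12}\rfloor$ and $\eta=4000\,\ell m^{-1/4}$. Call a
family $y_1,\ldots,y_r$ in $K-a$ {\it free} if $\sum k_jy_j\ne0$ for every
nonzero integer vector with $\max|k_j|\le\ell$. A free family has fewer
than $2000$ members. Indeed, $2000$ members would give $\ell^{2000}$
distinct sums $y=\sum k_jy_j$, $1\le k_j\le\ell$, all with
$|y|_*\le\eta<1/2$. For each of them $V^{m-1}(\Gamma'-y)>1/4$, so
$\Gamma'-y$ meets $\Gamma'$ and $y\in\Gamma-\Gamma$. Then
$\ell^{2000}\le4n^{12}$, which is false because $\ell\sim n^{1/156}$. Fix a
maximal free family $y_1,\ldots,y_r$, possibly empty. Every $y\in K-a$
satisfies an integer relation
\begin{equation}\label{4-1}
k_0y=k_1y_1+\cdots+k_ry_r,\qquad 1\le k_0\le\ell,\quad|k_j|\le\ell .
\end{equation}

Let $s=320$ and $\|\mu\|_*=\|\mu V^{(m-1)s}\|$. This seminorm is translation
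invariant and satisfies
\[
\|\mu\mu'\|_*\le\|\mu\|_*\|\mu'\|,\qquad
\Bigl\|\prod_{j=1}^s(\dl_{w_j}-1)\Bigr\|_*\le\prod_{j=1}^s|w_j|_* .
\]
Consider the truncated logarithm
\[
\Lg(y)=\sum_{j=1}^{s-1}\frac{(-1)^{j+1}}j(\dl_y-1)^j,
\]
for which $\|\Lg(y)\|\le C$ and $\Lg(0)=0$. By the formal identities for
$\log$ and $\exp$, the signed measures
\begin{equation}\label{4-2}
\Lg(y+y')-\Lg(y)-\Lg(y'),\qquad \dl_y-\sum_{j=0}^{s-1}\Lg(y)^j/j!
\end{equation}
are fixed polynomials in $\dl_y-1$ and $\dl_{y'}-1$ without terms of degree
less than $s$. Their seminorms are therefore at most $C\eta^s$ when
$|y|_*,|y'|_*\le\eta$.

Write \eqref{4-1} as a vanishing sum of at most $2000\ell$ terms $y$ or
$\pm y_j$. All partial sums have $|\cdot|_*\le\eta$. Applying the bound for
the first measure in \eqref{4-2} to the partial sums and to the pairs
$(y_j,-y_j)$, we get
\[
\|\Lg(y)-Z_y\|_*\le C\ell\eta^s,\qquad
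Z_y=\sum_{j=1}^r\frac{k_j}{k_0}\Lg(y_j).
\]
Since $\|Z_y\|\le C\ell$, the bound for the second measure gives
\[
\|\dl_y-E_y\|_*\le C(\ell\eta)^s\le Cn^{-320/156}\le\tfrac12n^{-2},
\qquad E_y=\sum_{j=0}^{s-1}Z_y^j/j! .
\]
All $E_y$ lie in the span of the monomials of degree less than $s$ in
$\Lg(y_1),\ldots,\Lg(y_r)$, a space of dimension at most $s^{2000}$. By
Carath\'eodory's theorem there is a measure $W\ge0$ on at most
$R_0=s^{2000}+1$ points of $K$, with mass $V(K)$, such that
\[
\sum_{x\in K}W(\{x\})E_{x-a}=\sum_{x\in K}V(\{x\})E_{x-a}.
\]
Then $\|V|_K-W\|_*\le n^{-2}$. As $(m-1)s\le m^3$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4a}]
Let $\theta=n^{-3/4}$. A binomial variable with parameters $n-1$ and
$\theta$ is smaller than $m^3$ with probability at most $n^{-4}$.
Consequently, if $V$ is a distribution, any product of $n-1$ or more
distributions which all dominate $\theta V$ can be written as
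\begin{equation}\label{4-3}
V^{m^3}\mu+\mu',\qquad\|\mu\|\le1,\quad\|\mu'\|\le n^{-4}.
\end{equation}

Starting from $F_0$ of Lemma \ref{l4a}, we construct distributions
$F_j=W_j+S_j+Y_j$ with nonnegative summands. Here $W_j$ is carried by at
most $jR_0$ points, $S_j$ has mass $j\theta$, and $Y_j\le F_0$ has mass
$w_j\le m^{-j/3}$. Initially $Y_0=F_0$. We stop when $w_j\le\theta$.

If $w_j>\theta$, let $V=Y_j/w_j$. Then $\theta V\le F_0$. By \eqref{4-3}
for $F_0^n$ and Lemma \ref{l4a}, $V^{m^3}$ has an atom of mass at least
$1/(4n^2)-n^{-4}\ge n^{-3}$. With $K$ and $W$ from Lemma \ref{l4b}, put
\begin{gather*}
W_{j+1}=W_j+(w_j-\theta)W,\qquad S_{j+1}=S_j+\theta V,\\
Y_{j+1}=(w_j-\theta)V|_{K^c}.
\end{gather*}
Both $F_j$ and $F_{j+1}$ dominate $\theta V$, and
\[
F_j^n-F_{j+1}^n=(w_j-\theta)(V|_K-W)\sum_{i=0}^{n-1}F_j^iF_{j+1}^{n-1-i}.
\]
So \eqref{4-3} and Lemma \ref{l4b} give
$\|F_j^n-F_{j+1}^n\|\le n(n^{-2}+2n^{-4})\le2/n$. Since
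$m^{-10}\le\theta$, the construction stops after at most $30$ steps. Take
the last $F_j$ as $\widetilde F$.
\end{proof}

\section{Approximation of multinomial distributions}

Fix $r\ge1$. We identify a summable signed measure on $\Z^r$ with its
generating function, so that $z_i$ is the unit mass at the $i$th unit
vector $e_i$. Put $z_0=1$. Let $n$ tend to infinity along a sequence, and let
\[
G=p_0+p_1z_1+\cdots+p_rz_r
\]
be a distribution depending on $n$. We assume that $p_i$, $n^{1/3}p_i$ and
$p_i/\ep$ have limits in $[0,\infty]$. Writing $\ka_i=\lim p_i/\ep$, we also
assume that
\begin{equation}\label{5-1}
p_0\ge c,\qquad\ka_i>0\quad(1\le i<r),\qquad\ka_r=0,\qquad p_r\ge n^{-3/4}.
\end{equation}
An index $i\ge1$ is called {\it heavy} if $\ka_i=\infty$ and {\it critical}
if $0<\ka_i<\infty$. The last coordinate will count the summands which come
from the unstructured part of $\widetilde F$. For $1\le i\le r$ put
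\[
\la_i=np_i,\qquad u_i=z_i-1,\qquad s_i=\sqrt{\la_i}\,u_i .
\]
For complex $z_1,\ldots,z_r$ let $\rho=\max(1,|s_1|,\ldots,|s_r|)$, and let
$\Omega$ be the polydisc $\{\rho\le n^{1/100}\}$. Since $\la_i\ge n^{1/4}$
for large $n$, the $u_i$ tend to zero uniformly on $\Omega$. Logarithms on
$\Omega$ are principal values.

A sequence of functions
\begin{equation}\label{5-2}
\Psi=\sum_{i=1}^rb_i\log z_i+\sum_k\nu(\{k\})(z^k-1)
\end{equation}
is called {\it admissible} if, for large $n$, $b\in\Z^r$, $\nu$ is a
nonnegative measure on a fixed finite subset of $\Z^r\setminus\{0\}$, and
\begin{gather}
b_r=0,\qquad\nu(\{k:k_r<0\})=0,\label{5-3}\\
\nu(\{e_i\})\ge c\la_i,\qquad\nu(\{k:k_i\ne0\})\le C\la_i
\quad(1\le i\le r).\label{5-4}
\end{gather}
Then $e^\Psi$ is a translated compound Poisson distribution on $\Z^r$. We
say that $\Psi$ has {\it error polynomial} $P$ if $P$ is a fixed real
polynomial of degree at most four and, uniformly on $\Omega$,
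\begin{equation}\label{5-5}
\Psi-n\log G=\ep P(s_1,\ldots,s_r)+o(\ep)\rho^4 .
\end{equation}

\begin{lem}\label{l5a}
For each monomial $s^\alpha$ we have $\|s^\alpha G^j\|\le C$ for $j\ge n/3$.
If $\alpha_r=0$, the same holds for $G_*=(G-p_rz_r)/(1-p_r)$ in place of $G$.
\end{lem}

\begin{proof}
Let $p'=\min(p_0,p_i)\ge cp_i$. Then $G$ dominates $2p'(1+z_i)/2$, and
$\|u_i((1+z_i)/2)^l\|\le2(l+1)^{-1/2}$ for $l\ge0$. If $Y$ is binomial with
parameters $j$ and $2p'$, then $E(Y+1)^{-1}\le(2jp')^{-1}$. Hence
$\|u_iG^j\|\le C(jp_i)^{-1/2}$ for all $j\ge1$. Now split $G^j$ into
$|\alpha|$ nearly equal powers. The argument for $G_*$ is the same.
\end{proof}

\begin{lem}\label{l5b}
If $\Psi$ is admissible with error polynomial $P$, then
\[
\|e^\Psi-G^n-\ep P(s)G^n\|=o(\ep).
\]
\end{lem}

\begin{proof}
Let $\Delta=\Psi-n\log G$, and let $\Delta_4$ be its Taylor polynomial of
degree four in $s$. By Cauchy's estimates on the unit polydisc, the
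coefficients of $\Delta_4-\ep P$ are $o(\ep)$. In view of Lemma \ref{l5a}, it
is enough to prove $\|\mu\|=o(\ep)$ for $\mu=e^\Psi-G^n-\Delta_4G^n$.

By Cauchy's estimates on $\Omega$, the coefficient of $s^\alpha$ in $\Delta$
is $O(\ep n^{(4-|\alpha|)/100})$, uniformly in $\alpha$. Consider the part of
the torus $|z_1|=\cdots=|z_r|=1$ where $\rho\le L$. It has measure
$O(L^r\prod\la_i^{-1/2})$, and on it
\[
|\mu(z)|\le|e^\Delta-1-\Delta_4|=O(\ep n^{-1/100}L^5).
\]
On the whole torus, for each $i$,
\[
|G|^2\le1-p_0p_i|u_i|^2,\qquad|e^\Psi|\le\exp(-\nu(\{e_i\})|u_i|^2/2).
\]
Hence $|\mu(z)|=O(n^2e^{-cL^2})$ where $\rho>L$. By the Cauchy--Schwarz
inequality and Parseval's identity, the total variation of $\mu$ on the box
$\{k:|k_i-\la_i|\le2L\sqrt{\la_i}\text{ for all }i\}$ is
$O(\ep n^{-1/100}L^{r+5})$.

Under $e^\Psi$ the $i$th coordinate has mean $\la_i+O(\ep\sqrt{\la_i})$, as
one sees by differentiating $\Delta$ at $s=0$. It has bounded jumps and
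variance $O(\la_i)$ by \eqref{5-4}. Bernstein's inequality shows that
$e^\Psi$ and $G^n$ give mass $O(e^{-cL^2})$ to
$\{|k_i-\la_i|>L\sqrt{\la_i}\}$. The signed measure $\Delta_4$ has bounded
support and norm $O(n^2)$. So the variation of $\mu$ outside the box is
$o(\ep)$ as well.
\end{proof}

The translation device mentioned in the introduction is expressed by
\begin{equation}\label{5-6}
\begin{split}
X_i&:=\log z_i-(z_i-1)+\tfrac13(z_i^{-1}-1)+\tfrac16(z_i^2-1)\\
&\phantom{:}=\tfrac1{12}u_i^4+O(|u_i|^5).
\end{split}
\end{equation}
Adding $X_i$ to \eqref{5-2} raises $b_i$ by one, removes L\'evy mass at
$e_i$, and creates L\'evy mass at $-e_i$ and $2e_i$.

\begin{prop}\label{p5a}
Along a subsequence there is an admissible $\Psi$ with error polynomial
\begin{equation}\label{5-7}
P_0(s)=\frac12\Bigl(\sum_{i\ \mathrm{critical}}\sqrt{\ka_i}\,s_i\Bigr)^2+P_3(s),
\end{equation}
where $P_3$ is a cubic form in the heavy variables only. Moreover, for every
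heavy $i$,
\begin{equation}\label{5-8}
\nu(\{ke_i\})/(\ep\la_i^{3/2})\to\infty,\qquad k=-1,1,2 .
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal B$ be the set of $i\ge1$ with $n^{1/3}p_i\to\infty$, and let
$\mathcal L=\{1,\ldots,r\}\setminus\mathcal B$. All indices in $\mathcal B$
are heavy, and $q=\sum_{j\in\mathcal L}p_j=O(n^{-1/3})$. Put
$U_i=p_i/(1-q)$ and
\begin{gather*}
U=\sum_{i\in\mathcal B\cup\{0\}}U_iz_i,\qquad
J=\check U^3\sum_{i\in\mathcal B\cup\{0\}}U_iz_i^3,\\
v=U\check U-1,\qquad y=\sum_{j\in\mathcal L}p_j(z_j\check U-1).
\end{gather*}
All estimates below are uniform on $\Omega$. They rest on
\[
p_i|u_i|\le\rho\sqrt{p_i/n},\qquad p_i|u_i|^2\le\rho^2/n .
\]

First consider $U$. Let $Z$ be a complex random variable equal to $\log z_i$
with probability $U_i$, $i\in\mathcal B\cup\{0\}$, and let
$m_j=E(Z-EZ)^j$. Then
\[
nE|Z|^4\le C\rho^4\sum_{i\in\mathcal B}\la_i^{-1}=o(\ep)\rho^4 .
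\]
With independent copies $Z_j$ of $Z$ we have $1+v=Ee^{Z_1-Z_2}$ and
$J=Ee^{3Z_1-Z_2-Z_3-Z_4}$. Up to errors $O(E|Z|^4)$, Taylor's formula gives
\[
\log U=EZ+m_2/2+m_3/6,\qquad v=m_2,\qquad J-1=6m_2+4m_3 .
\]
Therefore
\begin{equation}\label{5-9}
n\log U=n\sum_{i\in\mathcal B}U_i\log z_i+\frac n{24}(J-1)+\frac n4v
+o(\ep)\rho^4 .
\end{equation}

Next, $v=O(\rho^2/n)$ and
$\check U-1=-\sum_{\mathcal B}U_iu_i+O(\rho^2/n)=O(\rho n^{-1/2})$. Put
$a_j=p_j$ for $j\in\mathcal L$ and $a_i=-qU_i$ for $i\in\mathcal B$. Then
$|a_i|\le p_i$, $\sum|a_i|\le2q$, and
\[
y=\eta+\zeta+O(\rho^2n^{-7/6}),\qquad
\eta=\sum_{i\ \mathrm{heavy}}a_iu_i,\qquad
\zeta=\sum_{i\ \mathrm{not\ heavy}}p_iu_i .
\]
Here $\eta/\ep$ is a linear form in the heavy $s_i$ with bounded
coefficients, and $\zeta=O(\rho n^{-5/6})$. Expanding the logarithm of the
identity $G=U\bigl(1+(y-qv)/(1+v)\bigr)$, we obtain
\begin{equation}\label{5-10}
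n\log G=n\log U+ny-nqv-n\eta v-\frac n2(\eta+\zeta)^2+O(n^{-5/6}\rho^4).
\end{equation}

To imitate the terms of $-(\eta+\zeta)^2$ which contain $\eta$, let
\[
\eta_\pm=\sum_{i\ \mathrm{heavy}}|a_i|(z_i^{\pm\sgn a_i}-1)
=\pm\eta+\omega_\pm .
\]
Since $z_i^{-1}-1=-u_i+u_i^2/z_i$, the term $\omega_\pm$ is the sum of
$|a_i|u_i^2/z_i$ over the heavy $i$ with $\pm a_i<0$. In particular
$\omega_\pm=O(\rho^2/n)$, and
\begin{equation}\label{5-11}
n\eta_-(\eta_++2\zeta)=-n\eta^2-2n\eta\zeta+n\eta(\omega_--\omega_+)
+O(n^{-5/6}\rho^4).
\end{equation}

For heavy $i$ we have $n^{-1/3}\la_i\to\infty$ and
\[
n^{-1/3}\la_i+\ep\la_i^{3/2}=o\bigl(\min(\la_i,\ep\la_i^2)\bigr).
\]
We can therefore choose $K_i>0$ with
\begin{equation}\label{5-12}
n^{-1/3}\la_i+\ep\la_i^{3/2}=o(K_i),\qquad
K_i=o\bigl(\min(\la_i,\ep\la_i^2)\bigr).
\end{equation}
After changing $K_i$ by less than one, we may assume that $K_i+nU_i$ is an
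integer if $i\in\mathcal B$, and that $K_i$ is an integer otherwise. Define
\begin{align*}
\Psi={}&n\sum_{i\in\mathcal B}U_i\log z_i+\frac n{24}(J-1)
+n\Bigl(\frac14-q\Bigr)v+ny\\
&+\frac n2\eta_-(\eta_++2\zeta)+\sum_{i\ \mathrm{heavy}}K_iX_i .
\end{align*}
By \eqref{5-6} and \eqref{5-9}--\eqref{5-12},
\[
\Psi-n\log G=\frac n2\zeta^2+\eta\cdot n\Bigl(v+\frac{\omega_--\omega_+}2\Bigr)
+o(\ep)\rho^4 .
\]
We have $\sqrt n\,\zeta=\sum\sqrt{p_i}\,s_i$, summed over the indices that are
not heavy. This gives the first term of \eqref{5-7}. For heavy $i$ we have
$|u_i|\le\rho n^{-1/6}$. So the factor multiplying $\eta$ is a quadratic form
in the heavy $s_i$ with bounded coefficients, plus $O(\rho^3n^{-1/6})$. Along
a subsequence all coefficients converge, and \eqref{5-5} holds with a
polynomial of the form \eqref{5-7}.

It remains to check admissibility and \eqref{5-8}. The function $\Psi$ has
the form \eqref{5-2} with $b\in\Z^r$ and a signed measure $\nu$ on a fixed
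finite set, and \eqref{5-3} is clear. The terms with $J-1$, $v$ and $y$
contribute nonnegative measures to $\nu$. Their mass at $e_i$ is at least
$n(\frac14-q)U_0U_i$ for $i\in\mathcal B$, and at least $\la_iU_0$ for
$i\in\mathcal L$. Write $\eta_-=Y'-q'$ and $\eta_++2\zeta=Y''-q''$, where
$Y'$ and $Y''$ are nonnegative measures of masses $q',q''\le4q$. Then
\[
\eta_-(\eta_++2\zeta)=(Y'Y''-q'q'')-q''(Y'-q')-q'(Y''-q'').
\]
So the negative contributions of this term to $\nu$ are $O(q\la_i)$ at
$\pm e_i$ for heavy $i$, and $O(q\la_i)$ at $e_i$ for the other $i$. Finally,
$K_iX_i$ contributes $K_i/3$, $-K_i$ and $K_i/6$ at $-e_i$, $e_i$ and $2e_i$.
Now \eqref{5-12} gives $\nu\ge0$, \eqref{5-8}, and the first inequality in
\eqref{5-4}. The second holds for each of the contributions separately.
\end{proof}

\section{The exact constant}

Keep the setting of Section 5. Let $x_1,\ldots,x_{r-1}$ be nonzero reals and
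let $V$ be a distribution on $\R$, all depending on $n$. On summable signed
measures carried by $\{k\in\Z^r:k_r\ge0\}$ define a linear map $\Theta$ by
\[
\Theta(z^k)=\dl_{k_1x_1+\cdots+k_{r-1}x_{r-1}}V^{k_r}.
\]
It preserves convolutions and does not increase total variation. If $\Psi$ is
admissible, then $\Theta(e^\Psi)$ is defined by \eqref{5-3} and is a
translated compound Poisson distribution. If $\Psi$ has error polynomial $P$,
Lemma \ref{l5b} gives
\begin{equation}\label{6-1}
d(\Theta(G)^n)\le\ep\,\|\Theta(P(s)G^n)\|_K+o(\ep).
\end{equation}

Let $r\ge2$. A change of scale does not affect $d$. Passing to a subsequence,
we may thus assume that
\begin{equation}\label{6-2}
\sum_{1\le i<r}\la_ix_i^2=1,\qquad\sqrt{\la_i}\,x_i\to\xi_i\quad(1\le i<r).
\end{equation}
Put $\sigma^2=1-\lim(\sum_{1\le i<r}\sqrt{p_i}\,\xi_i)^2$. By the
Cauchy--Schwarz inequality, $\sigma^2\ge\lim p_0>0$. Let $\ph_\sigma$ be the
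centred normal density with variance $\sigma^2$. The next lemma shows that
only the restriction of $P$ to the line through $\xi$ matters in \eqref{6-1}.

\begin{lem}\label{l6a}
Let $P$ be a real polynomial of degree at most four in $s_1,\ldots,s_{r-1}$
with $P(0)=0$, and write $P(w\xi)=\sum_{j=1}^4c_jw^j$. Then
\[
\limsup\|\Theta(P(s)G^n)\|_K\le
\sup_x\Bigl|\sum_{j=1}^4(-1)^jc_j\ph_\sigma^{(j-1)}(x)\Bigr| .
\]
\end{lem}

\begin{proof}
Let $l=\lfloor(n-\sqrt n)/2\rfloor$. Since $np_r=o(n^{1/3})$, the binomial
expansion of $G^n=((1-p_r)G_*+p_rz_r)^n$ gives $G^n=G_*^{2l}\mu+\mu'$ with
$\|\mu\|\le1$ and $\|\mu'\|=O(n^{-3})$. Let $S=\Theta(P(s))$, so that
$\|S\|=O(n^2)$, and let $H$ be the translate of $\Theta(G_*^l)$ with mean
zero. Then
\[
\|\Theta(P(s)G^n)\|_K\le\|SH^2\|_K+o(1).
\]
By \eqref{6-2}, $\max|x_i|\to0$ and the variance of $H$ tends to
$\sigma^2/2$. Hence $\|H-\mathcal N\|_K\to0$, where $\mathcal N$ is the
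centred normal distribution with this variance. Lemma \ref{l5a} gives
$\|SH\|=O(1)$, and so $\|SH^2-SH\mathcal N\|_K\to0$.

We have $|\wh S(t)|\le C(|t|+t^4)$ and $\wh S(t)\to P(it\xi)$. Therefore
$t^{-1}\wh S(t)\wh H(t)\wh{\mathcal N}(t)$ converges in $L^1(\R)$ to
$t^{-1}P(it\xi)e^{-\sigma^2t^2/2}$. By Fourier inversion, the distribution
function of $SH\mathcal N$ converges uniformly to
$\sum_j(-1)^jc_j\ph_\sigma^{(j-1)}$.
\end{proof}

\begin{prop}\label{p6a}
Assume \eqref{6-2} and let $I=\{i:\xi_i\ne0\}$. For critical $i$ put
$\chi_i=\xi_i/\sqrt{\ka_i}$. The following hold along a subsequence.

{\rm(i)} If $I$ contains a heavy index, then $d(\Theta(G)^n)=o(\ep)$.

{\rm(ii)} If all indices in $I$ are critical and the $\chi_i$, $i\in I$, are
not all equal, then $d(\Theta(G)^n)=o(\ep)$.

{\rm(iii)} In the remaining case, with $\ka=\sum_{i\in I}\ka_i$,
\[
\limsup\ep^{-1}d(\Theta(G)^n)\le\min(A\ka,B\ka^{-2}).
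\]
\end{prop}

\begin{proof}
Take $\Psi$ and $P_0$ from Proposition \ref{p5a}, and write
$P_0(w\xi)=c_2w^2+c_3w^3$. In each case we modify $\Psi$ and then apply
\eqref{6-1} and Lemma \ref{l6a}.

(i) Let $i\in I$ be heavy. Add to $\Psi$ the Laurent polynomial
\[
-\ep\bigl(c_2\xi_i^{-2}s_i^2+c_3\xi_i^{-3}s_i^3/z_i\bigr).
\]
This changes $\nu$ only at $-e_i$, $e_i$ and $2e_i$, by
$O(\ep\la_i^{3/2})$. By \eqref{5-8} the result is admissible. Its error
polynomial is $P=P_0-c_2\xi_i^{-2}s_i^2-c_3\xi_i^{-3}s_i^3$, and $P(w\xi)=0$.

In the other two cases $\xi_i=0$ for all heavy $i$. Hence
\[
\sigma=1,\qquad c_3=0,\qquad
c_2=\frac12\Bigl(\sum_{i\in I}\ka_i\chi_i\Bigr)^2,\qquad
\sum_{i\in I}\ka_i\chi_i^2=1 .
\]
For critical $i$ we have $u_i=n^{-1/6}(\ka_i^{-1/2}+o(1))s_i$, and
$\ka_i^{-1/2}s_i$ becomes $\chi_iw$ on the line $s=w\xi$.

(ii) Choose $i,j\in I$ with $\chi_i\ne\chi_j$. For integers $k,l$ put
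$t=k\chi_i+l\chi_j$ and
\[
Q=t^2-k\chi_i^2-l\chi_j^2=t^2-t\chi_j-k\chi_i(\chi_i-\chi_j).
\]
For every $k$ there is an $l$ with $|t|\le|\chi_j|$. Since
$\chi_i(\chi_i-\chi_j)\ne0$, we can fix $k$ and $l$ with $Q<0$. Let
$\gamma=-2c_2/Q\ge0$ and add to $\Psi$
\begin{multline*}
\gamma n^{-1/3}(z_i^kz_j^l-1-ku_i-lu_j)\\
=\tfrac12\gamma n^{-1/3}\bigl((ku_i+lu_j)^2-ku_i^2-lu_j^2\bigr)
+O(n^{-5/6}\rho^3).
\end{multline*}
This adds nonnegative mass at $ke_i+le_j$ and changes the masses at $e_i$ and
$e_j$ by $O(n^{-1/3})$. So the result is admissible. Its error polynomial
satisfies $P(w\xi)=(c_2+\gamma Q/2)w^2=0$.

(iii) Now $\chi_i=\chi$ for all $i\in I$, so $\chi^2=1/\ka$ and $c_2=\ka/2$.
Using $\Psi$ itself we get the bound $\frac\ka2\sup|\ph'|=A\ka$. For the other
bound fix $i\in I$ and $\gamma\in\R$, and add $X_i+\gamma n^{-1/3}u_i^2$ to
$\Psi$. The masses at $-e_i$ and $2e_i$ increase by $1/3$ and
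$1/6+\gamma n^{-1/3}$, and the mass at $e_i$ changes by $O(1)$. The result is
admissible, and by \eqref{5-6} its error polynomial satisfies
\[
P(w\xi)=\Bigl(\frac\ka2+\frac\gamma\ka\Bigr)w^2+\frac{w^4}{12\ka^2}.
\]
With $c_0$ from Lemma \ref{l2a}, choose $\gamma$ so that this equals
$(w^4+(3-c_0)w^2)/(12\ka^2)$. By \eqref{2-1}, the bound of Lemma \ref{l6a} is
then $M/(12\ka^2)=B\ka^{-2}$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{t6a}
With $M$, $A$ and $B$ as in \eqref{1-3},
\[
\lim_{n\to\infty}n^{2/3}\sup_F\inf_{D\in ID}\|F^n-D\|_K
=(A^2B)^{1/3}=\Bigl(\frac M{96\pi e}\Bigr)^{1/3}.
\]
\end{thm}

\begin{proof}
Theorem \ref{t3a} with $\ka=(B/A)^{1/3}$ shows that the lower limit is at
least $(A^2B)^{1/3}$. The second equality follows from $A^2=1/(8\pi e)$.

For the upper bound choose a sequence of values of $n$, and distributions
$F=F_n$, along which $\ep^{-1}d(F^n)$ tends to $\limsup n^{2/3}\psi(n)$.
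Replacing $F$ by $\widetilde F$ of Theorem \ref{t4a} does not change this
limit. After passing to a subsequence, the set in that theorem has a fixed
number of points, and for the mass $p$ of each of them the quantities $p$,
$n^{1/3}p$ and $p/\ep$ have limits in $[0,\infty]$. By a translation we may
place the point of largest mass at $0$.

Collect into one measure $p_rV$ the part of $\widetilde F$ outside this set,
the atoms in the set with $p/\ep\to0$, and a portion $n^{-3/4}$ of the atom at
$0$. Then
\[
\widetilde F=p_0\dl_0+\sum_{1\le i<r}p_i\dl_{x_i}+p_rV=\Theta(G),
\]
and \eqref{5-1} holds. If $r=1$, then $P_0=0$ in Proposition \ref{p5a}, and
\eqref{6-1} gives $d(\widetilde F^n)=o(\ep)$. If $r\ge2$, we arrange
\eqref{6-2} and apply Proposition \ref{p6a}. The proof is completed by
\[
\min(A\ka,B\ka^{-2})\le(A\ka)^{2/3}(B\ka^{-2})^{1/3}=(A^2B)^{1/3}.
\qedhere
\]
\end{proof}

\begin{thm}\label{t6b}
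Let $\beta_n$ be binomial with parameters $n$ and $p\le1/2$, and suppose that
$n^{2/3}p\to\ka\in[0,\infty]$. Then \eqref{1-5} holds, the limit being $0$ if
$\ka=0$ or $\ka=\infty$. In particular, $d(\beta_n)/\psi(n)\to1$ if and only
if $\ka=(B/A)^{1/3}$.
\end{thm}

\begin{proof}
For $0<\ka<\infty$ the lower bound is Theorem \ref{t3a}. For the upper bound
apply the preceding proof, along an arbitrary subsequence, to
$\widetilde F=1-p+p\dl_1$. If $\ka=0$, then $r=1$. Otherwise $r=2$, and we are
in case (i) of Proposition \ref{p6a} if $\ka=\infty$, and in case (iii) if
$\ka<\infty$.
\end{proof}

The exact constant for the distance over intervals follows as well.

\begin{cor}\label{c6a}
We have
\[
\lim_{n\to\infty}n^{2/3}\sup_F\inf_{D\in ID}\|F^n-D\|_I=2(A^2B)^{1/3}.
\]
\end{cor}

\begin{proof}
Use Theorem \ref{t3a} for the lower bound, and Theorem \ref{t6a} together with
$\|\mu\|_I\le2\|\mu\|_K$ for the upper bound.
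\end{proof}

\noindent{\it Remark.} All approximating distributions constructed above are
translated compound Poisson. Hence Theorems \ref{t6a} and \ref{t6b} remain
true when $ID$ is replaced by this smaller class. Since we have argued by
subsequences, no rate of convergence in \eqref{1-4} is obtained, and the best
constant $C_2$ for which \eqref{1-2} holds for every $n$ is not determined.

\begin{thebibliography}{99}

\bibitem{A81} T.~V. Arak, On the rate of convergence in Kolmogorov's uniform
limit theorem. I, II, Theory Probab. Appl. {\bf26} (1982), 219--239 and
437--451.

\bibitem{A82} T.~V. Arak, An improvement of the lower bound for the rate of
convergence in Kolmogorov's uniform limit theorem, Theory Probab. Appl.
{\bf27} (1983), 826--832.

\bibitem{AZ} T.~V. Arak and A.~Yu. Zaitsev, Uniform limit theorems for sums of
independent random variables, Proc. Steklov Inst. Math. {\bf174} (1988).

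\bibitem{CN} V. \v{C}ekanavi\v{c}ius and S.~Y. Novak, Compound Poisson
approximation, Probab. Surveys {\bf19} (2022), 271--350.

\bibitem{Ch} G.~P. Chistyakov, Approach of $n$-fold convolutions of
distributions to infinitely divisible distributions, Dokl. Akad. Nauk SSSR
{\bf316} (1991), 1330--1333.

\bibitem{DP} P. Deheuvels and D. Pfeifer, On a relationship between Uspensky's
theorem and Poisson approximations, Ann. Inst. Statist. Math. {\bf40} (1988),
671--681.

\bibitem{EGZ} Yu.~S. Eliseeva, F. G\"otze and A.~Yu. Zaitsev, Arak inequalities
for concentration functions and the Littlewood--Offord problem,
arXiv:1506.09034.

\bibitem{Es} C.-G. Esseen, A moment inequality with an application to the
central limit theorem, Skand. Aktuarietidskr. {\bf39} (1956), 160--170.

\bibitem{KV} V.~A. Kaimanovich and A.~M. Vershik, Random walks on discrete
groups: boundary and entropy, Ann. Probab. {\bf11} (1983), 457--490.

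\bibitem{K56} A.~N. Kolmogorov, Two uniform limit theorems for sums of
independent random variables, Theory Probab. Appl. {\bf1} (1956), 384--394.

\bibitem{K63} A.~N. Kolmogorov, On the approximation of distributions of sums
of independent summands by infinitely divisible distributions, Sankhy\=a
Ser.~A {\bf25} (1963), 159--174.

\bibitem{LC} L. Le Cam, On the distribution of sums of independent random
variables, in: Bernoulli 1713, Bayes 1763, Laplace 1813, Springer, 1965,
179--202.

\bibitem{LS} A. Lindner and K. Sato, Properties of stationary distributions of
a sequence of generalized Ornstein--Uhlenbeck processes, Math. Nachr. {\bf284}
(2011), 2225--2248.

\bibitem{M60} L.~D. Meshalkin, On approximation of a multinomial distribution
by infinitely divisible laws, Teor. Veroyatnost. i Primenen. {\bf5} (1960),
114--124.

\bibitem{M61} L.~D. Meshalkin, On approximations of distribution functions of
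sums by infinitely divisible laws, Teor. Veroyatnost. i Primenen. {\bf6}
(1961), 257--275.

\bibitem{Pre} E.~L. Presman, On the approximation of binomial distributions by
means of infinitely divisible ones, Theory Probab. Appl. {\bf28} (1984),
393--403.

\bibitem{Pro} Yu.~V. Prokhorov, On a uniform limit theorem of A.~N. Kolmogorov,
Theory Probab. Appl. {\bf5} (1960), 98--106.

\bibitem{Sa} K. Sato, L\'evy Processes and Infinitely Divisible Distributions,
Cambridge University Press, 1999.

\bibitem{TV} T. Tao and V. Vu, Inverse Littlewood--Offord theorems and the
condition number of random discrete matrices, Ann. of Math. {\bf169} (2009),
595--632.

\bibitem{Tc} V. Tchakaloff, Formules de cubatures m\'ecaniques \`a coefficients
non n\'egatifs, Bull. Sci. Math. {\bf81} (1957), 123--134.

\end{thebibliography}
\end{document}
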